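\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,latexsym,amsmath,amsfonts}
\numberwithin{equation}{section}
\def\Re{{\rm Re \,}}
\def\Im{{\rm Im \,}}
\def\Ai{{\rm Ai}}
\def\tr{{\rm tr\,}}
\def\bigO{{\cal O}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Remark}[theorem]{Remark}
\newenvironment{remark}{\begin{Remark}\rm}{\end{Remark}}
\newenvironment{proof}{\rm \trivlist \item[\hskip \labelsep{\bf Proof. }]}{\hspace*{\fill}$\Box$\endtrivlist}

\begin{document}
\title{Global solutions to the KdV equation for initial data without decay or periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Cauchy problem for the Korteweg-de Vries equation on the line, with initial data which have no prescribed behavior at infinity. We prove that a unique global solution exists if the data are bounded together with more than $3/2$ derivatives. The same holds for smooth data of size $o(|x|)$, whose derivatives are allowed to grow; here $o(|x|)$ cannot be replaced by $\bigO(|x|)$. No smallness, ergodicity or spectral condition is needed. In particular, almost periodic data with two bounded derivatives remain almost periodic in space for all time. The proof uses a $g$-function, whose jumps we control by local parametrices built from truncations of the data.
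\end{abstract}

\section{Introduction}
We consider the Cauchy problem for the Korteweg-de Vries (KdV) equation
\begin{equation}\label{KdV}
u_t-6uu_x+u_{xxx}=0,\qquad u(x,0)=u_0(x),\qquad x\in\R,
\end{equation}
with real initial data. For decaying and for periodic data, it is globally well-posed even in $H^{-1}$ \cite{KV,KT}. Much less is known if $u_0$ is merely bounded together with some derivatives, or if it oscillates and grows. The conserved quantities are then infinite. Moreover short waves travel arbitrarily fast, so that remote parts of the data can act on a given point in an arbitrarily short time.

\medskip

Global solutions have been constructed when the data have additional structure. This includes data which decay on one side \cite{GR}, decaying perturbations of suitable known solutions \cite{Laurens}, and white noise \cite{KMV}. Unbounded data were treated by Menikoff \cite{Menikoff} and by Kenig, Ponce, and Vega \cite{KPV}, under conditions which force higher derivatives to decay. Deift \cite{Deift} drew attention to almost periodic data. In that setting there is a local result for quasi-periodic data \cite{Tsugawa}, and there are global results for small analytic data with Diophantine frequencies \cite{DG} and for reflectionless data with suitable spectrum \cite{BDGL,EVY}.

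Two works are closest to ours. Kotani \cite{Kotani} constructed the KdV flow for potentials whose spectrum is bounded below and whose Weyl functions admit an expansion close to the real axis. He showed that this class contains sufficiently smooth bounded ergodic potentials, in particular smooth almost periodic ones. Chapouto, Killip, and Vi\c{s}an \cite{CKV} proved that bounded solutions are unique, and that rough almost periodic data can lose their almost periodicity. As far as we know, the existence of a bounded solution for general data with a given number of bounded derivatives has remained open, and so has existence for general oscillating data which are unbounded below. In this paper we solve both problems.

\medskip

Our argument has a parallel in the analysis by Claeys \cite{C} of a special KdV solution which grows like $|x|^{1/3}$ and solves the second member of the Painlev\'e I hierarchy. That solution has infinite energy too, but it is governed by a $g$-function in the sense of \cite{DVZ}. Outside a finite window on the real line, the $g$-function has purely imaginary boundary values on one side and no jump on the other side. The solution is read off from an expansion at infinity, and the size of the window bounds the size of the solution, whether it oscillates or not. We prove an a priori estimate of a similar form for general data. We have no modulation equations at our disposal inside the window, but a sign condition will be sufficient there.

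\medskip

Let $I$ be an interval containing $0$. An {\em admissible solution} on $I$ is a real continuous function $u$ on $\R\times I$ which solves $u_t-3(u^2)_x+u_{xxx}=0$ in the sense of distributions, and for which
\begin{equation}\label{linear}
\sup_{x\in\R,\ t\in I_0}\frac{|u(x,t)|}{1+|x|}<\infty\qquad\mbox{for every compact $I_0\subset I$.}
\end{equation}
It is called global if $I=\R$. We fix a smooth function $0\leq\chi\leq 1$, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. The uniformly local Sobolev space $H^s_{\rm ul}$ is defined by the norm $\sup_{y}\|\chi(\cdot-y)f\|_{H^s}$. It contains the space $C_b^{s'}$ of bounded H\"older functions if $s'>s$.

\begin{theorem}{\bf (Uniqueness)}\label{theorem: uniq}
Two admissible solutions on $I$ with the same initial data are equal.
\end{theorem}

\begin{theorem}{\bf (Bounded data)}\label{theorem: bdd}
Let $u_0\in H^s_{\rm ul}$ be real, with $s>3/2$. Then (\ref{KdV}) has a global admissible solution, and it is bounded on every strip $|t|\leq T$. In addition, the following holds.
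\begin{itemize}
\item[(i)] If $s<2$ or if $s$ is an integer, then
\begin{equation}\label{bound bdd}
\sup_{x\in\R}|u(x,t)|\leq C(1+|t|)^{\frac{2}{2s+1}},
\end{equation}
where $C$ depends only on $s$ and on the norm of $u_0$.
\item[(ii)] If $u_0$ and all its derivatives are bounded, then $u$ is smooth, and $\sup_x|\partial_x^ju(x,t)|\leq C_{j,\epsilon}(1+|t|)^\epsilon$ for all $j\geq0$ and $\epsilon>0$.
\item[(iii)] If a sequence of data is bounded in $H^s_{\rm ul}$ and converges locally uniformly to $u_0$, then the solutions converge to $u$ locally uniformly on $\R^2$.
\end{itemize}
\end{theorem}

\begin{theorem}{\bf (Unbounded data)}\label{theorem: unb}
Let $u_0$ be real.
\begin{itemize}
\item[(i)] Suppose that $u_0$ is smooth and that, for some $0\leq \nu<1/2$,
\begin{equation}\label{hyp smooth}
u_0(x)=o(|x|),\qquad u_0^{(j)}(x)=\bigO(|x|^{1+\nu j})\quad\mbox{for all $j\geq 1$},\qquad\mbox{as $x\to\pm\infty$.}
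\end{equation}
Then (\ref{KdV}) has a smooth global solution with $u(x,t)=o(|x|)$ as $x\to\pm\infty$, uniformly for bounded $t$.
\item[(ii)] Suppose that $u_0\in H^n_{\rm loc}$ for an integer $n\geq 1$ and that, for some $A>0$ and $0\leq\gamma<n-\frac12$,
\begin{equation}\label{hyp rough}
\int_{-R}^R\left(|u_0^{(n)}|^2+|u_0|^{n+2}\right)dx\leq AR^\gamma,\qquad\mbox{for $R\geq 1$.}
\end{equation}
Then (\ref{KdV}) has a global admissible solution, and with $C=C(n,\gamma,A)$ we have
\begin{equation}\label{bound unb}
|u(x,t)|\leq C\left(1+|x|+|t|^{\frac{1}{1-\beta}}\right)^\beta,\qquad \beta=\frac{2\gamma}{2n+3}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
The growth condition in (\ref{hyp smooth}) is sharp. For $u_0(x)=\alpha x$ with $\alpha\neq0$, the function $\alpha x/(1-6\alpha t)$ solves (\ref{KdV}) and blows up, so that by Theorem \ref{theorem: uniq} there is no global admissible solution. On the other hand, (\ref{hyp smooth}) holds for $u_0(x)=x\sin x/\log(2+x^2)$. None of the derivatives of this function is bounded, and its Schr\"odinger operator is unbounded below.
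\end{remark}

\begin{remark}
The exponent $3/2$ is the one at which dispersive focusing occurs for the linear equation $u_t+u_{xxx}=0$. The function $\Ai(-x)(1+x^2)^{-1/4}$ belongs to $C_b^{3/2}$, and the integral representing the linear solution at $(x,t)=(0,\frac13)$ is $\int\Ai(-y)^2(1+y^2)^{-1/4}dy=\infty$. Bona and Saut \cite{BS} used data of this type to obtain $L^2$ solutions to (\ref{KdV}) which are initially smooth and bounded, and which become unbounded. We do not prove a non-existence result in our class for $s\leq 3/2$.
\end{remark}

\begin{corollary}\label{corollary}
\begin{itemize}
\item[(i)] If $u_0\in H^s_{\rm ul}$, $s>3/2$, is almost periodic in the sense of Bohr, then so is $u(\cdot,t)$ for every $t$. If $u_0(x)=F(\alpha x)$ with $F\in C^2(\mathbb T^d)$ real and $\alpha\in\R^d$ arbitrary, then $u(x,t)=U(\alpha x,t)$ with $U$ continuous on $\mathbb T^d\times\R$.
\item[(ii)] If $u_0$ is a real stationary random process with paths in $H^2_{\rm loc}$ and $\mathbb E\int_0^1(u_0''^2+u_0^4)dx<\infty$, then (\ref{KdV}) almost surely has a unique global admissible solution.
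\end{itemize}
\end{corollary}
Part (ii) applies to every stationary Gaussian process whose spectral measure has a finite fourth moment.

\subsection{Riemann-Hilbert problem for KdV}\label{section: RHP}
The Lax pair for (\ref{KdV}) is
\begin{equation}\label{Lax}
\psi_{xx}=(u-z)\psi,\qquad \psi_t=P\psi:=(3u+4z)\psi_x-(u\psi)_x.
\end{equation}
A {\em wave function} is a distributional solution to (\ref{Lax}) for which $\psi$ and $\psi_x$ are continuous. For $z$ in the upper half plane $\C_+$, we write $z=\lambda+i\eta=k^2$, with $k$ in the first quadrant. Primes on $\psi$ and $u$ denote $x$-derivatives, and we set
\begin{equation}
m=\psi'/\psi,\qquad J=\Im(\overline{\psi}\psi')=|\psi|^2\,\Im m.
\end{equation}

Let $u$ be an admissible solution. By (\ref{linear}), the operator $-\partial_x^2+u_0$ is in the limit point case at $\pm\infty$ \cite[Chapter 9]{CL}. For $z\notin\R$ it has unique Weyl solutions $\psi_\pm$, square integrable at $\pm\infty$ and equal to $1$ at $x=0$. They are analytic in $z$, and $J_\pm(x)=\eta\int_x^{\pm\infty}|\psi_\pm|^2dy$. We will see that they extend to wave functions $\psi_\pm(x,t;z)$. Define
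\[
Y(z)=Y(z;x,t)=\begin{pmatrix}\psi_+&\psi_-\\ \psi_+'&\psi_-'\end{pmatrix},\qquad Y_0(z)=Y(z;0,0).
\]
The matrix $Y_0$ depends only on $u_0$. We will show that $Y$ solves the following Riemann-Hilbert (RH) problem.

\subsubsection*{RH problem for $Y$:}
\begin{itemize}
\item[(a)] $Y$ is analytic in $\C\setminus\R$, and $Y(\bar z)=\overline{Y(z)}$.
\item[(b)] $YY_0^{-1}$ extends to an entire function with determinant $1$, which is $\bigO(e^{C|z|^{3/2}})$ for some $C$.
\item[(c)] As $z\to\infty$ with $\frac\pi4\leq\arg z\leq\frac{3\pi}4$,
\begin{equation}\label{RHP c}
Y(z)=\begin{pmatrix}1&0\\0&ik\end{pmatrix}\left[\begin{pmatrix}1&1\\1&-1\end{pmatrix}+\bigO(k^{-1})\right]\begin{pmatrix}e^{i\theta}&0\\0&e^{-i\theta}\end{pmatrix},\qquad\theta=kx+4k^3t.
\end{equation}
\end{itemize}
Condition (b) expresses that $Y$ has the same jump on $\R$ as $Y_0$, without reference to boundary values. Thus $Y_0$ takes over the role which the Stokes multipliers play in \cite{C}.

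\subsubsection*{Outline}
In Section \ref{section: Lax}, we show that the sign of $J$ propagates with finite speed for bounded $z$, and we deduce Theorem \ref{theorem: uniq}. Section \ref{section: g} contains the a priori estimate. In Section \ref{section: existence}, we combine it with bounds for reflection coefficients to prove Theorems \ref{theorem: bdd} and \ref{theorem: unb}. Corollary \ref{corollary} is proved in Section \ref{section: cons}. The letters $C,c$ denote positive constants which may change from line to line.

\section{Lax pair and uniqueness}\label{section: Lax}
In this section, $u$ is an admissible solution.

\subsection{Construction of the wave functions}
The following lemma is standard if $u$ is smooth.

\begin{lemma}\label{lemma: Lax}
For $z\in\C$, there is exactly one wave function with given values of $\psi$ and $\psi'$ at $(0,0)$. The matrix $\Phi(z;x,t)$ which maps those values to the values at $(x,t)$ is entire in $z$, real for real $z$, has determinant $1$, and is $\bigO(e^{C|z|^{3/2}})$ for fixed $(x,t)$. Every wave function satisfies
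\begin{equation}\label{J}
J_x=-\eta|\psi|^2,\qquad J_t=-\eta\left(4|\psi'|^2+(8\lambda-2u)|\psi|^2\right),
\end{equation}
and, in the sense of distributions on the set where $\psi\neq0$,
\begin{equation}\label{logpsi}
(\log\psi)_t=(2u+4z)m-u_x.
\end{equation}
\end{lemma}
\begin{proof}
We work on $[-X,X]\times I_0$, with $X\geq1$ and $I_0\ni0$ a compact interval. Take $K\geq1$ such that $|z|<K^2/2$, and $|u|\leq K^2/2$ on $[-X-1,X+1]\times I_0$. Let $\omega\geq0$ be smooth with integral $1$ and support in $[-\frac12,\frac12]$, and put $\omega_K(x)=K\omega(Kx)$ and
\[
\Pi f=\left(\int\omega_Kf\,dx,\ K^{-1}\int\omega_Kf'\,dx\right)^T.
\]
If $f''=(u-z)f$, the vector $(f,f'/K)$ solves a linear system whose matrix has norm at most $K$. Hence $\Pi f$ differs from the value of this vector at $0$ by a relative error of at most $e^{1/2}-1<1$. So for each $t$ there is a unique row $E=(E_1,E_2)$ of solutions for which $\Pi E$ is the identity matrix. Both $E$ and $E'/K$ are continuous in $(x,t)$, analytic in $z$, and bounded by $Ce^{K|x|}$. Moving the outer derivatives onto $\omega_K$, we see that the matrix $B(t)=\Pi PE$ is continuous in $t$, analytic in $z$, and $\bigO(K^3)$.

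Any wave function has the form $\psi=E\,\mathbf c(t)$ with $\mathbf c=\Pi\psi$, and applying $\Pi$ to (\ref{Lax}) gives $\dot{\mathbf c}=B\mathbf c$. This proves uniqueness.

Conversely, let $\dot{\mathbf c}=B\mathbf c$ and $\psi=E\mathbf c$. Let $u^\delta$ be a mollification of $u$ in $x$. It is $C^1$ in $t$, together with all its $x$-derivatives, and
\[
u^\delta_t-6u^\delta u^\delta_x+u^\delta_{xxx}=h^\delta_x,\qquad h^\delta=3(u^2)^\delta-3(u^\delta)^2\to0\quad\mbox{uniformly as $\delta\to0$.}
\]
Repeat the construction with $u^\delta$ and the same $\mathbf c(0)$. We obtain $\psi^\delta$ with $\psi^\delta\to\psi$ and $\psi_x^\delta\to\psi_x$ uniformly. The error $e=\psi^\delta_t-P^\delta\psi^\delta$ satisfies $\Pi e=0$, and direct differentiation gives
\[
e''-(u^\delta-z)e=h_x^\delta\psi^\delta.
\]
By variation of constants and one integration by parts, this equation has a solution $e_0$ with $e_0,e_0'=\bigO(\sup|h^\delta|)$. Since $e=e_0-E^\delta\Pi e_0$, both $e$ and $e'$ tend to $0$ uniformly. Hence $\psi$ is a wave function.

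Up to the errors $e$ and $e'$, the mollified functions satisfy
\[
\psi_t=(2u+4z)\psi'-u'\psi,\qquad \psi'_t=u'\psi'+\big((2u+4z)(u-z)-u''\big)\psi.
\]
These equations imply (\ref{J}), (\ref{logpsi}), and the constancy of Wronskians, with errors which vanish as $\delta\to0$. By uniqueness, $\Phi$ does not depend on $X,I_0,K$ and is real for real $z$. Its analyticity and growth follow from those of $E$ and $B$.
\end{proof}

\subsection{Propagation of the sign condition}
If $\psi''=(u-z)\psi$ and $|u-z|\leq K^2$ on an interval $\Delta$ of length $1/K$, then
\begin{equation}\label{short}
Q(y):=|\psi(y)|^2+K^{-2}|\psi'(y)|^2\leq C_1K\int_\Delta|\psi|^2dx,\qquad\mbox{for $y\in\Delta$,}
\end{equation}
with an absolute constant $C_1\geq1$. Indeed, after scaling to $K=1$, this follows from $\|\psi''\|_{L^2}\leq\|\psi\|_{L^2}$ and $H^2(\Delta)\subset C^1(\Delta)$. We set $C_0=5C_1$.

\begin{lemma}\label{lemma: cone}
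Let $z\in\C_+$, $|z|\leq K^2/2$, and $\ell=C_0K^2|t-t_0|+1/K$. Suppose that $|u|\leq K^2/2$ on $[x-\ell,x+\ell]$ at all times between $t_0$ and $t$. Then every wave function satisfies
\[
J(x+\ell,t_0)\leq J(x,t)\leq J(x-\ell,t_0).
\]
\end{lemma}
\begin{proof}
By (\ref{J}), $J$ is $C^1$ and non-increasing in $x$, and $|J_t|\leq5\eta K^2Q$. On subintervals $\Delta$ of length $1/K$, (\ref{short}) gives
\[
\int_\Delta|J_t|dy\leq-C_0K^2\int_\Delta J_xdy.
\]
Let $\Delta(\tau)=x+C_0K^2|t-\tau|+[0,1/K]$. It follows that the mean of $J(\cdot,\tau)$ over $\Delta(\tau)$ does not decrease as $\tau$ moves from $t_0$ to $t$. This mean is at least $J(x+\ell,t_0)$ for $\tau=t_0$, and at most $J(x,t)$ for $\tau=t$. For the second inequality, we use the mirror image of $\Delta(\tau)$ with respect to $x$.
\end{proof}

The next lemma is a quantitative form of the contraction of Weyl's disks. Time is fixed in it.

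\begin{lemma}\label{lemma: disk}
Let $z\in\C_+$, and let $\psi$ solve $\psi''=(u-z)\psi$ with $J>0$ on $[x,x+1]$.
\begin{itemize}
\item[(i)] Let $\tilde\psi$ be a second such solution. If $K\geq1$ and $|u|,|z|\leq K^2/2$ on $[x,x+1]$, then at the point $x$,
\begin{equation}\label{disk}
|m-\tilde m|\leq\delta\sqrt{\Im m\ \Im\tilde m},\qquad \delta=CK^2\eta^{-1}e^{-c\eta/K}.
\end{equation}
\item[(ii)] If $|u|\leq M$ on $[x,x+1]$ with $M\geq1$, and if $\frac\pi4\leq\arg z\leq\frac{3\pi}4$ and $|z|\geq CM$, then $|m(x)-ik|\leq CM/|k|$.
\end{itemize}
The constants are absolute. The same statements hold for solutions with $J<0$ on $[x-1,x]$, with $-ik$ in place of $ik$.
\end{lemma}
\begin{proof}
For $x\leq y\leq x+1-1/K$, (\ref{short}) gives
\[
J(y)\geq J(y)-J(y+1/K)\geq\frac{\eta}{C_1K}Q(y)\geq\frac{2\eta}{C_1K^2}J(y).
\]
Hence $J(y)\leq Ce^{-c\eta/K}J(x)$ at $y=x+(\lfloor K\rfloor-1)/K$, and likewise for $\tilde J$. Evaluating the Wronskian $W$ of $\psi$ and $\tilde\psi$ at this point, we find
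\[
|W|^2\leq K^2Q(y)\tilde Q(y)\leq C_1^2K^4\eta^{-2}J(y)\tilde J(y)\leq\delta^2J(x)\tilde J(x).
\]
Division by $|\psi(x)\tilde\psi(x)|^2$ gives (i).

For (ii), note that $\mu=m-ik$ satisfies
\begin{equation}\label{Riccati}
\mu'+2ik\mu+\mu^2=u.
\end{equation}
The solution $\tilde\mu$ to (\ref{Riccati}) which vanishes at $x+1$ is determined by
\[
\tilde\mu(y)=-\int_y^{x+1}e^{2ik(y'-y)}\big(u(y')-\tilde\mu(y')^2\big)dy'.
\]
For $|z|\geq CM$, the right hand side is a contraction of the ball $|\tilde\mu|\leq M/\Im k$, and $\tilde m=ik+\tilde\mu$ lies in $\C_+$. Part (i) with $K^2=2|z|$ now gives $|m-\tilde m|\leq(\delta+\delta^2)\Im\tilde m\leq C|k|e^{-c|k|}$, which proves (ii). The last statement follows by reflection in $x$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem: uniq}}
We first show that the wave functions $\psi_\pm$ of Section \ref{section: RHP} satisfy
\begin{equation}\label{signs}
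J_+(x,t)>0>J_-(x,t),\qquad\mbox{for $z\in\C_+$ and all $(x,t)$.}
\end{equation}
In other words they remain Weyl solutions; for this property in other classes of solutions, see \cite{Rybkin}. Let $|u|\leq M(1+|x|)$ on a compact time interval, and suppose that (\ref{signs}) holds at a time $t_0$. For $|x|$ large and $|t-t_0|\leq1/(12C_0M)$, Lemma \ref{lemma: cone} applies with $K^2=6M|x|$, because then $\ell\leq|x|$. This gives (\ref{signs}) for large $|x|$, and by monotonicity for all $x$. Starting from $t_0=0$, we reach any time in finitely many steps.

Conditions (a) and (b) for $Y=\Phi Y_0$ follow from Lemma \ref{lemma: Lax}. To verify (c), note that $\psi_+$ has no zeros by (\ref{signs}). Let $F=\log\psi_+-i\theta$, with $F(0,0)=0$. By Lemma \ref{lemma: disk} (ii), $F_x=\mu=\bigO(k^{-1})$ locally uniformly in $(x,t)$. By (\ref{logpsi}) and (\ref{Riccati}),
\[
F_t=2u\mu+2ik\mu^2-(\mu^2+\mu_x)_x.
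\]
Testing against the fixed function $\omega(x)$, we obtain $\frac{d}{dt}\int\omega Fdx=\bigO(k^{-1})$. Thus $F=\bigO(k^{-1})$ locally uniformly. The same argument applies to $\psi_-$ with $-k$ in place of $k$, and (\ref{RHP c}) follows.

Now let $\tilde u$ be a second admissible solution with the same data. Then $\tilde Y_0=Y_0$, so that $X=Y\tilde Y^{-1}$ is entire and of order at most $3/2$. By (a) and (c), we have $X_{11}\to1$ and $X_{12}\to0$ along the four rays $\arg z=\pm\frac\pi4,\pm\frac{3\pi}4$. The Phragm\'en-Lindel\"of principle in the four sectors between them, followed by Liouville's theorem, gives $X_{11}=1$ and $X_{12}=0$. Therefore $\psi_+=\tilde\psi_+$ for all $(x,t)$, and $u=z+\psi_+''/\psi_+=\tilde u$. \hfill$\Box$

\section{A priori estimate}\label{section: g}
In this section $u_0$ is a real Schwartz function. Then (\ref{KdV}) has a global solution which is smooth in $t$ with values in the Schwartz class \cite{Kato}. We look for bounds which do not depend on the decay of $u_0$.

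\subsection{Construction of the $g$-function}
We recall some scattering theory \cite{DT}. A real Schwartz potential $v$ has Jost solutions $f_\pm\sim e^{\pm ikx}$ as $x\to\pm\infty$. They are analytic in $z\in\C_+$ and continuous up to $\R$. For $k>0$,
\begin{equation}\label{ab}
f_-=a\overline{f_+}+bf_+,\qquad r=\frac ba,\qquad |a|^{-2}=1-|r|^2,
\end{equation}
where $r$ is the reflection coefficient. For $z=\lambda<-\|v\|_\infty$, the functions $f_\pm f_\pm'$ are strictly increasing and vanish at $\pm\infty$. Hence $f_\pm>0$ and $f_+'<0<f_-'$. Define
\[
w_v(\lambda)=\begin{cases}|r(\sqrt\lambda)|,&\mbox{for $\lambda>0$,}\\ 1,&\mbox{for $-\|v\|_\infty\leq\lambda\leq0$,}\\ 0,&\mbox{for $\lambda<-\|v\|_\infty$.}\end{cases}
\]

Our $g$-function is $g=\frac12\log(\psi_+/\psi_-)$, which equals $i\theta+\bigO(k^{-1})$ by (\ref{RHP c}). We will work with
\begin{equation}\label{def p}
p=g_x=\frac{m_+-m_-}{2}=\frac{\psi_+'\psi_--\psi_+\psi_-'}{2\psi_+\psi_-},\qquad S(z)=\log p-\log(ik).
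\end{equation}
By (\ref{signs}) we have $\Im p>0$ for $z\in\C_+$, and we take the arguments of $p$ and $ik$ in $(0,\pi)$. Write $\Xi(\lambda)=\Im S(\lambda+i0)$. We assign the weight $j+2$ to the $j$-th derivative of a potential, and we add weights in products.

\subsubsection*{RH problem for $S$:}
\begin{itemize}
\item[(a)] $S$ is analytic in $\C_+$, and $|\Im S|<\pi$.
\item[(b)] $|\Xi|\leq\pi w_v$ almost everywhere on $\R$, with $v=u(\cdot,t)$.
\item[(c)] As $z\to i\infty$, we have $S(z)\sim-\frac12\sum_{l\geq0}d_lz^{-l-1}$. Here $d_0=u$, and for $l\geq1$,
\begin{equation}\label{dl}
d_l=(-\tfrac14)^lu^{(2l)}+\mbox{a polynomial of weight $2l+2$ in $u,\ldots,u^{(2l-2)}$.}
\end{equation}
\end{itemize}

Condition (c) is the classical expansion obtained by iterating (\ref{Riccati}), see \cite{GHSZ}. To check (b), note that $\psi_\pm(\cdot,t)$ are square integrable at $\pm\infty$ by (\ref{J}) and (\ref{signs}). So we may replace them in (\ref{def p}) by the Jost solutions of $v$. For $\lambda>0$, (\ref{ab}) gives
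\begin{equation}\label{p band}
\frac{ik}{p}=|f_+|^2\left(1+r\,f_+/\overline{f_+}\right),
\end{equation}
so that $|\Xi|\leq\arcsin|r|\leq\frac\pi2|r|$. For $\lambda<-\|v\|_\infty$, both $p$ and $ik$ are negative, and $\Xi=0$.

The equation $\Xi=0$ implies that $p$ is imaginary if $\lambda>0$, and real if $\lambda<0$. These are the conditions which hold outside the window in \cite{C}, where the spectral variable is $\zeta=-z$.

Since $r$ decays rapidly, (a)--(c) imply $S(z)=\frac1\pi\int\frac{\Xi(\lambda)}{\lambda-z}d\lambda$, and therefore
\begin{equation}\label{trace}
d_l=\frac2\pi\int\lambda^l\,\Xi(\lambda)d\lambda,\qquad u+2zS(z)=\frac2\pi\int\frac{\lambda}{\lambda-z}\Xi(\lambda)d\lambda.
\end{equation}
These trace formulas and the bound (b) are known \cite{GHS,GHSZ}. They are not sufficient for us, because $|r|$ may be close to $1$ on long intervals if the support of $u_0$ is long. We will show that on each scale of $\lambda$, the data may be truncated.

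\subsection{Local parametrices}
Let $c_0=1/(4C_0)$, $T\geq1$, and $\rho\geq8T/c_0$. Until the end of Section \ref{section: matching}, we assume that for some $\tau\in[0,T]$,
\begin{equation}\label{boot}
|u(y,t)|\leq\frac{c_0}{3T}(|y|+\rho),\qquad\mbox{for $y\in\R$, $|t|\leq\tau$.}
\end{equation}
Fix $(x,t)$ with $|t|\leq\tau$. For $R\geq|x|+\rho$, put
\[
v_R=\chi(\cdot/R)u_0,\qquad w_R=w_{v_R},\qquad \Lambda=c_0R/T,\qquad U_R=\{z\in\C_+:|z|<\Lambda\}.
\]
By (\ref{boot}), $|u|\leq\Lambda$ on $[-2R,2R]\times[-\tau,\tau]$.

Let $\psi^R_\pm$ be the wave functions {\em of the solution $u$} which, at time $0$ and on $[-2R,2R]$, coincide with the Jost solutions {\em of the potential $v_R$}. They exist because $v_R=u_0$ on this interval. By Lemma \ref{lemma: Lax}, they are analytic in $z\in\C_+$ and continuous up to $\R$. We define the parametrix $S_R$, as well as $p_R$ and $\Xi_R$, by using $\psi^R_\pm$ in (\ref{def p}).

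\begin{proposition}\label{prop: param}
At the point $(x,t)$, the parametrix has the following properties, with absolute constants $C,c$.
\begin{itemize}
\item[(a)] $S_R$ is analytic in $U_R$, and $|\Im S_R|<\pi$.
\item[(b)] $|\Xi_R|\leq\pi w_R$ almost everywhere on $(-\Lambda,\Lambda)$.
\item[(c)] $|\Im(S-S_R)(z)|\leq C\Lambda\eta^{-1}e^{-c\eta/\sqrt\Lambda}$ for $z\in U_R$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $z\in U_R$. At time $0$ we have $J^R_+>0>J_-^R$ on $[-2R,2R]$. We apply Lemma \ref{lemma: cone} with $K^2=2\Lambda$ at the points $(y,t)$ with $|y-x|\leq1$. This is allowed since $\ell\leq R/2+1$ and thus $|y|+\ell\leq2R$. We obtain $J^R_+>0>J^R_-$ on $[x-1,x+1]$ at time $t$. Hence $\Im p_R>0$, which gives (a).

For $\lambda>0$, the matrix $\Phi$ is real and has determinant $1$. So the relations $\psi^R_-=a\overline{\psi^R_+}+b\psi^R_+$ and $J^R_+=k$ hold for all $(x,t)$, with the coefficients $a,b$ of $v_R$. Thus (\ref{p band}) holds for $p_R$, with $\psi_+^R$ in place of $f_+$, and (b) follows for $\lambda>0$.

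Next let $-\Lambda<\lambda<-\|v_R\|_\infty$. Follow the curve $\dot X=-(2u(X,\cdot)+4\lambda)$ from $(x,t)$ back to time $0$. Its speed is at most $6\Lambda$ as long as $|X|\leq2R$. Since $6\Lambda T<R/2$, it stays in this interval. Along the curve, (\ref{Lax}) reads $\frac{d}{dt}\psi=-u_x\psi$, so that $\psi^R_\pm(x,t)>0$. The Wronskian in (\ref{def p}) is constant and negative. Hence $p_R<0$ and $\Xi_R=0$. For the remaining $\lambda$, (b) follows from (a).

Finally, we apply (\ref{disk}) to $m_+,m_+^R$ and to $m_-,m^R_-$. By the Cauchy-Schwarz inequality,
\[
|p-p_R|\leq\delta\sqrt{\Im p\ \Im p_R}\leq\delta\sqrt{|p\,p_R|}.
\]
On the other hand $|p-p_R|\geq2\sqrt{|p\,p_R|}\,\sin\frac12|\arg p-\arg p_R|$. So $|\arg p-\arg p_R|\leq\frac\pi2\delta$, which is (c).
\end{proof}

\subsection{Matching on the real line}\label{section: matching}
The estimate (c) says nothing close to the real line, and $\Xi$ need not be close to $\Xi_R$ pointwise. Their smooth averages are close, however.

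\begin{proposition}\label{prop: match}
Let $F$ be smooth and supported in $[-\frac12,\frac12]$, and let $N\geq1$. With $C_N$ depending only on $N$,
\begin{equation}\label{match}
\left|\int F(\lambda/\Lambda)\Xi(\lambda)d\lambda\right|\leq\pi\int|F(\lambda/\Lambda)|w_R(\lambda)d\lambda+C_N\Lambda^{1-N/2}\|F\|_{C^{2N}}.
\end{equation}
\end{proposition}
\begin{proof}
The function $h=\Im(S-S_R)=\arg p-\arg p_R$ is harmonic in $U_R$, and $|h|<\pi$. For $0<y<\frac34$, let
\[
H(y)=\int F(\xi)h(\Lambda(\xi+iy))d\xi.
\]
By harmonicity, $H^{(2N)}$ is given by the same integral with $(-1)^NF^{(2N)}$ in place of $F$. Hence $|H^{(2N)}|\leq\pi\|F\|_{C^{2N}}$. Taking the finite difference of order $2N$ with step $\epsilon=\Lambda^{-1/4}/(4N)$, we obtain
\[
|H(0+)|\leq\epsilon^{2N}\sup|H^{(2N)}|+4^N\max_{1\leq j\leq2N}|H(j\epsilon)|.
\]
By Proposition \ref{prop: param} (c), the maximum is at most $C_N\Lambda^{1/4}e^{-c\Lambda^{1/4}/N}\|F\|_\infty$. Thus $|H(0+)|\leq C_N\Lambda^{-N/2}\|F\|_{C^{2N}}$. By dominated convergence, $\Lambda H(0+)=\int F(\lambda/\Lambda)(\Xi-\Xi_R)d\lambda$. Now use Proposition \ref{prop: param} (b).
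\end{proof}

\subsection{Final estimate}
We sum (\ref{match}) over dyadic scales and remove the assumption (\ref{boot}). For $\sigma\geq0$, define
\begin{equation}\label{def D}
D_\sigma(R)=\int_\R(1+|\lambda|)^\sigma w_R\,d\lambda+\sum_{j=1}^\infty\ \int_{|\lambda|\geq2^{j-3}c_0R/T}(1+|\lambda|)^\sigma w_{2^jR}\,d\lambda.
\end{equation}
Apart from $T$, this quantity involves only the initial data.

\begin{proposition}\label{prop: apriori}
There is an absolute constant $C_2\geq1$ with the following property. Let $T\geq1$ and $\rho\geq8T/c_0$, and suppose that
\begin{equation}\label{cond rho}
C_2(1+D_0(R))\leq\frac{c_0R}{6T},\qquad\mbox{for all $R\geq\rho$.}
\end{equation}
Then for $x\in\R$, $|t|\leq T$, and $R=|x|+\rho$, we have
\begin{align}
&\label{est dl}|d_l(x,t)|\leq C(1+D_l(R)),&&\mbox{for $l=0,1,\ldots$,}\\
&\label{est S}|u(x,t)+2iLS(iL)|\leq CL^{-\sigma}(1+D_\sigma(R)),&&\mbox{for $0<\sigma\leq1$, $L\geq c_0R/T$.}
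\end{align}
The first constant depends only on $l$, and the second is absolute.
\end{proposition}
\begin{proof}
First assume (\ref{boot}) and $|t|\leq\tau$. Let $0\leq\phi\leq1$ be smooth, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Put $\Lambda_j=2^jc_0R/T$, $\phi_0=\phi$, and $\phi_j(\xi)=\phi(\xi)-\phi(2\xi)$ for $j\geq1$. Then $\sum_j\phi_j(\lambda/\Lambda_j)=1$, and for $j\geq1$ the $j$-th term is supported in $|\lambda|\geq\Lambda_j/8$. We insert this partition in (\ref{trace}), and we apply (\ref{match}) with radius $2^jR$ to the $j$-th term.

For (\ref{est dl}), we take $F(\xi)=\Lambda_j^l\xi^l\phi_j(\xi)$ and $N=2l+4$. The main terms add up to at most $\pi D_l(R)$, and the errors to at most $C\sum_j\Lambda_j^{-1}\leq C$.

For (\ref{est S}), we take $F(\xi)=\phi_j(\xi)\,\xi/(\xi-iL/\Lambda_j)$ and $N=6$. We have $|F(\lambda/\Lambda_j)|\leq(|\lambda|/L)^\sigma$. Since $L\geq\Lambda_0$, we also have $\|F\|_{C^{12}}\leq C\min(1,\Lambda_j/L)\leq C(\Lambda_j/L)^\sigma$. Summation gives (\ref{est S}).

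Let $C_2\geq1$ be a constant for which (\ref{est dl}) holds with $l=0$. Since $|u_0(x)|\leq\|v_R\|_\infty\leq D_0(R)$, condition (\ref{cond rho}) implies (\ref{boot}) for $\tau=0$. Whenever (\ref{boot}) holds, (\ref{est dl}) and (\ref{cond rho}) show that it holds with half the right hand side. As $t\mapsto u(\cdot,t)$ is continuous in the supremum norm, the set of $\tau$ satisfying (\ref{boot}) is open and closed in $[0,T]$. So we may take $\tau=T$.
\end{proof}

\section{Global existence}\label{section: existence}
\subsection{Estimates for the reflection coefficient}
Write $\mathcal E_n(v)=\int(|v^{(n)}|^2+|v|^{n+2})dx$.

\begin{lemma}\label{lemma: r}
Let $v\in C_c^\infty(\R)$ be real, and let $K\geq1$.
\begin{itemize}
\item[(i)] For integers $n\geq1$, with $C=C(n)$,
\[
\int_K^{2K}|r|^2dk\leq C\mathcal E_n(v)K^{-2n-2},\qquad \|v\|_\infty\leq C\mathcal E_n(v)^{\frac2{2n+3}}.
\]
\item[(ii)] If $1<s<2$ and $\|v\|_\infty\leq M$, then with $C=C(s,M)$,
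\[
\int_K^{2K}|r|^2dk\leq C\|v\|_{H^s}^2K^{-2s-2}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
By (\ref{ab}), $|r|^2\leq2\log|a|$. Let $-\kappa_j^2$ be the negative eigenvalues of $-\partial_x^2+v$. The Zakharov-Faddeev identities \cite{ZF} express $\int_0^\infty k^{2n+2}\log|a|dk$ as a linear combination, with universal coefficients, of $\sum_j\kappa_j^{2n+3}$ and of integrals of monomials of weight $2n+4$ in $v$ and its derivatives. The Lieb-Thirring inequality \cite{LT} gives $\sum_j\kappa_j^{2n+3}\leq C\int|v|^{n+2}dx$. After integration by parts, the monomials contain only derivatives of order at most $n$. Their integrals are $\bigO(\mathcal E_n(v))$, by H\"older's inequality and the Gagliardo-Nirenberg inequalities
\[
\int|v^{(j)}|^{\frac{2n+4}{j+2}}dx\leq C\mathcal E_n(v),\qquad 0\leq j\leq n.
\]
The bound for $\|v\|_\infty$ is a Gagliardo-Nirenberg inequality as well. This proves (i).

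For (ii), we expand a perturbation determinant, as in \cite{KVZ}. By (i) with $n=1$, we may assume that $K^2\geq4M$. Let $G=(K^2-\partial_x^2)^{-1/2}v(K^2-\partial_x^2)^{-1/2}$, so that $\|G\|\leq M/K^2\leq\frac14$. The Jost-Pais formula $a(iK)=\det(1+G)$ \cite[Chapter 5]{Simon} and the dispersion relation for $a$ \cite{ZF} give
\begin{equation}\label{disp}
\sum_{l=1}^\infty\frac{(-1)^{l+1}}{l}\tr G^l=\sum_j\log\frac{K-\kappa_j}{K+\kappa_j}+\frac2\pi\int_0^\infty\frac{K\log|a(k)|}{k^2+K^2}dk.
\end{equation}
From both sides we subtract the terms in $K^{-1}$, $K^{-3}$, $K^{-5}$ of the expansion as $K\to\infty$. On the right, what remains is
\[
\bigO\Big(K^{-7}\sum_j\kappa_j^7\Big)-\frac{2}{\pi K^5}\int_0^\infty\frac{k^6\log|a|}{k^2+K^2}dk,\qquad\mbox{where }\sum_j\kappa_j^7\leq C\int v^4dx\leq C\|v\|_{L^2}^2.
\]
On the left, $\tr G=\frac1{2K}\int v\,dx$ leaves no remainder. The term $\tr G^2=\frac1K\int\frac{|\hat v(\xi)|^2}{\xi^2+4K^2}d\xi$ leaves
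\[
\frac1{16K^5}\int\frac{\xi^4|\hat v(\xi)|^2}{\xi^2+4K^2}d\xi\leq CK^{-3-2s}\|v\|_{H^s}^2.
\]
Next, with $v_i=v(x_i)$,
\[
\tr G^3=(2K)^{-3}\iiint e^{-K(|x_1-x_2|+|x_2-x_3|+|x_3-x_1|)}v_1v_2v_3\,dx_1dx_2dx_3.
\]
We have $v_1v_2v_3=\frac13\sum_iv_i^3-\frac16(v_1+v_2+v_3)\sum_{i<j}(v_i-v_j)^2$. The first part contributes a multiple of $K^{-5}$, and the second contributes $\bigO(K^{-7}\|v'\|_{L^2}^2)$. Finally, the terms with $l\geq4$ are bounded by $\sum_{l\geq4}\|G\|^{l-2}\tr G^2\leq CK^{-7}\|v\|^2_{L^2}$. Altogether,
\[
K^{-5}\int_0^\infty\frac{k^6\log|a|}{k^2+K^2}dk\leq CK^{-3-2s}\|v\|_{H^s}^2.
\]
Restricting the integral to $[K,2K]$, we obtain (ii).
\end{proof}

For data which grow almost linearly, we use a WKB estimate instead.

\begin{lemma}\label{lemma: WKB}
Let $0\leq\nu<\frac12$, and let $A_0,A_1,\ldots$ be constants. Suppose that $v$ is real, smooth, and supported in an interval of length $A_0\lambda$, with $|v|\leq\lambda/2$ and $|v^{(j)}|\leq A_j\lambda^{1+\nu j}$ for $j\geq1$. Then $r(\sqrt\lambda)=\bigO(\lambda^{-N})$ as $\lambda\to+\infty$ for every $N$, uniformly in $v$.
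\end{lemma}
\begin{proof}
Put $h=\lambda^{\nu-1/2}$, and define
\[
m_0=i\sqrt{\lambda-v},\qquad e_l=m_l'+m_l^2+\lambda-v,\qquad m_{l+1}=m_l-\frac{e_l}{2m_l}.
\]
Then $e_0=m_0'$ and $e_{l+1}=-\big(\frac{e_l}{2m_l}\big)'+\big(\frac{e_l}{2m_l}\big)^2$. By induction on $l$, we have for all $j$ and large $\lambda$ that
\[
e_l^{(j)}=\bigO(\lambda^{1+\nu j}h^{l+1}),\qquad m_l^{(j)}=\bigO(\lambda^{1/2+\nu j}),\qquad m_l=m_0+\bigO(\lambda^{1/2}h).
\]
In particular $\Im m_l\geq\frac12\sqrt\lambda$. Outside the support of $v$, we have $m_l=ik$ and $e_l=0$.

The function $m=f_+'/f_+$ takes values in $\C_+$ and solves $m'=v-\lambda-m^2$. The flow of this equation consists of real M\"obius maps, which preserve the hyperbolic metric $|dm|/\Im m$. Hence the hyperbolic distance between $m$ and $m_l$ changes at a rate of at most $|e_l|/\Im m_l$. To the right of the support, this distance is $0$. To the left, it is at least $|m-ik|/|m+ik|=|r|$. Thus $|r|=\bigO(\lambda^{3/2}h^{l+1})$, and $l$ is arbitrary.
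\end{proof}

\subsection{Passage to the limit}
\begin{proposition}\label{prop: compact}
Let $\mathcal F$ be a set of real Schwartz functions, and let $0<\sigma\leq1$. Suppose that for every $T\geq1$,
\[
\sup_{u_0\in\mathcal F}D_0(R)=o(R),\qquad\sup_{u_0\in\mathcal F}D_\sigma(R)=\bigO(R^2),\qquad\mbox{as $R\to\infty$.}
\]
Then for every $u_0$ in the closure of $\mathcal F$, (\ref{KdV}) has a global admissible solution, which depends continuously on $u_0$. Closure and continuity refer to locally uniform convergence.
\end{proposition}
\begin{proof}
For each $T$, we can choose one $\rho$ such that (\ref{cond rho}) holds for all of $\mathcal F$, and such that $D_\sigma(R)\leq CR^2$ for $R\geq\rho$. By (\ref{est dl}), the solutions satisfy (\ref{linear}) uniformly.

By (\ref{def p}) and the Riccati equation, $S_x=-(m_++m_-)$. On compact sets of $(x,t)$, Lemma \ref{lemma: disk} (ii) therefore gives $S_x(iL)=\bigO(L^{-1/2})$ for large $L$. Together with (\ref{est S}), this yields
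\[
|u(x,t)-u(y,t)|\leq CL^{-\sigma}+CL^{1/2}|x-y|
\]
on compact sets, for all large $L$. So the solutions are locally equicontinuous in $x$. By the equation, their mollifications in $x$ at any fixed scale are locally Lipschitz in $t$, uniformly over $\mathcal F$. Hence the solutions are locally equicontinuous in $(x,t)$.

By the Arzel\`a-Ascoli theorem, their closure in $C(\R^2)$ is compact, and it consists of global admissible solutions. On this compact set, the map $u\mapsto u(\cdot,0)$ is continuous, and it is injective by Theorem \ref{theorem: uniq}. It is thus a homeomorphism onto the closure of $\mathcal F$.
\end{proof}

To control derivatives, we use the following consequence of (\ref{dl}). If $B\geq1$, then on any interval of length $1$,
\begin{equation}\label{derivatives}
|d_j|\leq CB^{j+1}\ \mbox{ for $j\leq l$}\qquad\Longrightarrow\qquad|u^{(j)}|\leq C'B^{1+j/2}\ \mbox{ for $j\leq2l$.}
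\end{equation}
This follows by induction on $l$. Formula (\ref{dl}) bounds $u^{(2l)}$, and then $u^{(2l-1)}$ is bounded by interpolation on subintervals of length $B^{-1/2}$.

\subsection{Proof of Theorem \ref{theorem: bdd} and Theorem \ref{theorem: unb} (ii)}
Suppose that, uniformly for $u_0$ in a family $\mathcal F\subset C_c^\infty(\R)$, the truncations $v_R$ and their reflection coefficients $r_R$ satisfy
\begin{equation}\label{hyp r}
\|v_R\|_\infty\leq CR^\beta,\qquad\int_K^{2K}|r_R|^2dk\leq CR^\gamma K^{-2s-2},\qquad\mbox{for $R,K\geq1$,}
\end{equation}
where $0\leq\gamma<s-\frac12$ and $\beta=\frac{2\gamma}{2s+3}<1$. Let $0\leq2\sigma<s-\frac12-\gamma$, and put $q=\frac{2s-1}4-\sigma>\frac\gamma2$. By the Cauchy-Schwarz inequality, $\int_K^{2K}k^{2\sigma+1}|r_R|dk\leq CR^{\gamma/2}K^{-2q}$. Summing over dyadic $K$, we get for $L\geq1$,
\begin{equation}\label{tail}
\int_{|\lambda|\geq L}(1+|\lambda|)^\sigma w_Rd\lambda\leq CR^{\gamma/2}L^{-q}=CR^{\beta(\sigma+1)}(R^\beta/L)^q.
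\end{equation}
The negative axis obeys this bound too, since its contribution is $\bigO(R^{\beta(\sigma+1)})$ and vanishes for $L>CR^\beta$.

By (\ref{tail}) with $L=R^\beta$ and by $w_R\leq1$, the first term in (\ref{def D}) is $\bigO(R^{\beta(\sigma+1)})$. The $j$-th term of the sum is at most $CT^q(2^jR)^{\gamma/2-q}$, and these bounds form a convergent geometric series. Therefore
\begin{equation}\label{D bound}
D_\sigma(R)\leq CR^{\beta(\sigma+1)},\qquad\mbox{for $R\geq\max\big(8T/c_0,\,T^{\frac1{1-\beta}}\big)$,}
\end{equation}
with $C$ independent of $T$. So Proposition \ref{prop: compact} applies. Moreover (\ref{cond rho}) holds with $\rho=CT^{1/(1-\beta)}$ for a large constant $C$. Taking $T=1+|t|$ in (\ref{est dl}) and using (\ref{derivatives}), we obtain
\begin{equation}\label{general bound}
|\partial_x^ju(x,t)|\leq C\left(1+|x|+|t|^{\frac1{1-\beta}}\right)^{\beta(1+j/2)},\qquad\mbox{for $0\leq j\leq2l<s-\tfrac12-\gamma$,}
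\end{equation}
with $l$ an integer. These bounds pass to the closure of $\mathcal F$, with derivatives in the weak sense. It remains to choose $\mathcal F$.

\medskip

For Theorem \ref{theorem: unb} (ii), the Leibniz rule and interpolation on $[-3R,3R]$ give
\[
\mathcal E_n(v_R)\leq C\int_{-3R}^{3R}\left(|u_0^{(n)}|^2+R^{-2n}u_0^2+|u_0|^{n+2}\right)dx\leq C(1+A)R^\gamma,
\]
where we used $u_0^2\leq1+|u_0|^{n+2}$. It follows that the truncations of $u_0$, and their mollifications at scales at most $1$, satisfy (\ref{hyp rough}) with one constant $A'=A'(n,\gamma,A)$. Let $\mathcal F$ consist of all real functions in $C_c^\infty(\R)$ which satisfy (\ref{hyp rough}) with the constant $A'$. Its closure contains $u_0$. The last display and Lemma \ref{lemma: r} (i) give (\ref{hyp r}) with $s=n$. Hence the solution exists, and (\ref{bound unb}) is (\ref{general bound}) with $j=0$.

\medskip

For Theorem \ref{theorem: bdd}, we may lower $s$ and assume that $s<2$ or that $s$ is an integer. Let $\mathcal F$ consist of all real functions in $C_c^\infty(\R)$ with $H^s_{\rm ul}$ norm at most $M$. By truncation and mollification, its closure contains any given bounded set of real functions in $H^s_{\rm ul}$ if $M$ is large. On $\mathcal F$ we have $\|v_R\|_\infty\leq C$ and $\|v_R\|_{H^s}^2\leq CR$. So Lemma \ref{lemma: r} gives (\ref{hyp r}) with $\gamma=1$, which is allowed precisely when $s>3/2$. This proves existence and (iii).

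Since $\mathcal F$ is invariant under translations, the bound (\ref{general bound}) at $x=0$ holds for the supremum over $x$. As $\frac{\beta}{1-\beta}=\frac2{2s+1}$, we obtain (i). For (ii), we let $s$ be an arbitrarily large integer; smoothness in $t$ then follows from the equation. \hfill$\Box$

\subsection{Proof of Theorem \ref{theorem: unb} (i)}
Let $\mathcal F=\{\chi(\cdot/N)u_0:N\geq1\}$. Uniformly on $\mathcal F$, the truncations satisfy $\|v_R\|_\infty=o(R)$ and $\|v_R^{(j)}\|_\infty=\bigO(R^{1+\nu j})$. Fix $T$, and let $0<\epsilon<c_0/(4T)$. For large $R$, Lemma \ref{lemma: WKB} applies to $v_R$ for all $\lambda\geq\epsilon R$, and $w_R$ vanishes for $\lambda\leq-\epsilon R$. Thus for every $\sigma\geq0$,
\[
\int_{|\lambda|\geq\epsilon R}(1+|\lambda|)^\sigma w_Rd\lambda=\bigO(R^{-1}),\qquad\mbox{and hence}\quad D_\sigma(R)\leq2(1+\epsilon R)^{\sigma+1}+\bigO(R^{-1}).
\]
Since $\epsilon$ is arbitrary, $D_\sigma(R)=o(R^{\sigma+1})$ uniformly on $\mathcal F$. Proposition \ref{prop: compact} gives a global solution, which is $o(|x|)$ by (\ref{est dl}) with $l=0$. By (\ref{est dl}) and (\ref{derivatives}), all its $x$-derivatives are locally bounded. By the equation, it is smooth. \hfill$\Box$

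\section{Consequences and possible generalizations}\label{section: cons}
We first prove Corollary \ref{corollary}, and then comment on other equations.

\subsubsection*{Almost periodic data}
A closed ball around $0$ of real functions in $H^s_{\rm ul}$ is invariant under translations and compact for locally uniform convergence. Fix $t$. By Theorem \ref{theorem: bdd} (iii), the map $u_0\mapsto u(0,t)$ is uniformly continuous on this ball. By uniqueness, the flow commutes with translations. So for every $\epsilon>0$ there is a $\delta>0$ such that, on the ball,
\[
\|u_0-\tilde u_0\|_\infty\leq\delta\qquad\Longrightarrow\qquad\|u(\cdot,t)-\tilde u(\cdot,t)\|_\infty\leq\epsilon.
\]
Every $\delta$-almost period of $u_0$ is thus an $\epsilon$-almost period of $u(\cdot,t)$, and $u(\cdot,t)$ is almost periodic. In the quasi-periodic case, let $U(\vartheta,t)$ be the value at $(0,t)$ of the solution with data $F(\vartheta+\alpha x)$. These data are bounded in $H^2_{\rm ul}$, so that $U$ is continuous, and $u(x,t)=U(\alpha x,t)$. This proves part (i). We make no claim about almost periodicity in $t$.

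\subsubsection*{Random data}
Under the conditions of part (ii), Birkhoff's ergodic theorem shows that $R^{-1}\int_{-R}^R(u_0''^2+u_0^4)dx$ almost surely has a finite limit. Hence (\ref{hyp rough}) holds with $n=2$, $\gamma=1$, and a random constant $A$. Theorems \ref{theorem: uniq} and \ref{theorem: unb} complete the proof.

\subsubsection*{Other integrable equations}
Our a priori estimate rests on a sign condition which propagates with finite speed for bounded $z$, and on a trace formula with bounded integrand. We expect both to be available for the higher KdV flows and for the defocusing nonlinear Schr\"odinger equation, with other thresholds for growth and regularity. We have not carried this out. It would also be interesting to know whether the exponent in (\ref{bound bdd}) is optimal.

\end{document}
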